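# Positive expansion implies absolutely continuous invariant measures for random maps in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study random compositions of $C^r$ maps of a compact manifold over an arbitrary ergodic base. Suppose the upper average rate of least expansion exceeds a fixed $\lambda>R/r$ on some set, where $R$ is the growth rate of the Jacobian per dimension. We prove that finitely many ergodic absolutely continuous invariant measures describe almost every point of that set. Nothing is assumed about the critical set or about recurrence to it. For $C^\infty$ maps this gives a necessary and sufficient condition for the existence of an expanding absolutely continuous invariant measure. The proof also covers random interval maps with arbitrarily recurrent discontinuities, and so strengthens the main theorem of Araújo and Solano.

## 1. Results

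### 1.1. Setting

Let $\theta$ be an ergodic measure-preserving map of a probability space $(\Omega,\mathbb P)$, which we may take to be complete. We assume neither invertibility nor a topology. Let $M$ be a compact connected smooth Riemannian manifold of dimension $d\ge1$, possibly with boundary, with normalized volume $\mathrm{vol}$. Consider a measurable skew product
$$F(\omega,x)=(\theta\omega,f_\omega(x)),\qquad f^n_\omega=f_{\theta^{n-1}\omega}\circ\dots\circ f_\omega .$$
Put $\mathbf m=\mathbb P\times \mathrm{vol}$. An *acip* is an $F$-invariant probability $\mu\ll\mathbf m$. By ergodicity of $\theta$, its marginal on $\Omega$ is $\mathbb P$.

For real $r>1$ we assume one of the following, for some function $A\ge1$ with $\log A\in L^1(\mathbb P)$.

**$(S_r)$ Smooth maps.** Each $f_\omega:M\to M$ is $C^r$, and $\|f_\omega\|_{C^r}\le A(\omega)$.

**$(I_r)$ Interval maps with discontinuities.** Here $M=[0,1]$. There is a measurable set $S\subset\Omega\times M$ with finite sections $S_\omega\supset\{0,1\}$ such that $f_\omega$ is $C^1$ with nonzero derivative off $S_\omega$, and
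$$\#S_\omega+\sup|f_\omega'|+\operatorname{var}\big(|f'_\omega|^{1/(r-1)}\big)\le A(\omega).$$
The variation is summed over the components of $[0,1]\setminus S_\omega$.

The case $r=\infty$ means that the condition holds for every finite $r$, with $A$ depending on $r$.

Call $(\omega,x)$ *regular* if $x\in\operatorname{int}M$ and $\det Df_\omega(x)\ne0$ in case $(S_r)$, or if $x\notin S_\omega$ in case $(I_r)$. Let $U^n_\omega$ be the open set of $x$ such that $F^k(\omega,x)$ is regular for $0\le k<n$. Let $X$ be the set of points whose whole forward orbit is regular.

For a linear map $L$, write $\operatorname{co}(L)=\min_{|v|=1}|Lv|$. This equals $\|L^{-1}\|^{-1}$ when $L$ is invertible. Put $a_n(\omega,x)=\operatorname{co}(Df^n_\omega(x))$ for $x\in U^n_\omega$, and $a_n=0$ elsewhere. Define
$$\chi_q(z)=\limsup_{n\to\infty}\frac1{nq}\sum_{k<n}\log a_q(F^kz),\qquad \chi=\sup_{q\ge1}\chi_q .$$
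Thus $\chi_1>0$ is the usual non-uniform expansion condition, required only along a subsequence of times. When $d=1$, every $\chi_q$ is almost everywhere the upper Lyapunov exponent $\limsup\frac1n\log|(f^n_\omega)'(x)|$.

By subadditivity, we may define
$$R=\lim_{n\to\infty}\frac1n\int R_n\,d\mathbb P<\infty,\qquad R_n(\omega)=\frac1d\log^+\sup_{U^n_\omega}|\det Df^n_\omega| .$$
Note that $\log^+a_n\le R_n$. We set $R/\infty=0$.

For an ergodic acip $\mu$, Kingman's theorem identifies the smallest fibre Lyapunov exponent as
$$\lambda_{\min}(\mu)=\sup_n\frac1n\int\log a_n\,d\mu .$$
If $\mu(X)=1$, its *basin* $\mathcal B(\mu)$ is the set of points of $X$ whose orbit enters $\{d\mu/d\mathbf m>0\}$. For every real-valued $\varphi\in L^1(\mu)$, the Birkhoff averages of $\varphi$ converge to $\int\varphi\,d\mu$ at $\mathbf m$-almost every point of $\mathcal B(\mu)$; see §2.1. In particular, if $\Omega$ is Polish, the empirical measures of almost all these points converge weakly to $\mu$.

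### 1.2. Statements

**Theorem 1.** *Assume $(S_r)$ or $(I_r)$, with $1<r\le\infty$, and let $q\ge1$.*

*(a) For every $\lambda>R/r$, the set $\{\chi_q>\lambda\}$ is, up to an $\mathbf m$-null set, the union of the basins of finitely many ergodic acips.*

*(b) For every $\lambda>0$, $\delta_0\in(0,1]$ and $0\le\varepsilon<(r-1)\lambda$, the same holds for*
$$\{\chi_q>\lambda\}\cap\Big\{z:\ \limsup_n\frac1n\sum_{k<n}\log^+\frac{\delta_0}{a_1(F^kz)}\le\varepsilon\Big\}.$$

Part (a) is the main result. Part (b) shows that the threshold disappears if some control of recurrence is available.

**Corollary 2.** *Assume $(S_r)$ or $(I_r)$. Up to a null set, $\{\chi>R/r\}$ is the union of the basins of the ergodic acips $\mu$ with $\lambda_{\min}(\mu)>R/r$. For each such $\mu$ we have $\log a_1\in L^1(\mu)$ and*
$$\lim_n\tfrac1n\log a_n=\chi=\lambda_{\min}(\mu)\quad\text{almost everywhere on }\mathcal B(\mu).$$
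*Under $(S_r)$, almost every point of $\mathcal B(\mu)$ has slow recurrence to the critical set.*

*In particular, for $r=\infty$, an ergodic acip with all fibre exponents positive exists if and only if $\mathbf m\{\chi>0\}>0$.*

Slow recurrence has its usual meaning. If $\Delta(\omega,x)$ is the distance from $x$ to $\{\det Df_\omega=0\}$, the upper Birkhoff average of $1_{\{\Delta<t\}}\log(1/\Delta)$ tends to $0$ as $t\to0$.

**Corollary 3.** *Let $f_\omega$ be interval maps that are $C^3$, with nonzero derivative and nonpositive Schwarzian derivative, off the finite sections $S_\omega$ of a measurable set. Suppose that $\log^+\#S_\omega$ and $\log^+\sup|f'_\omega|$ are integrable. Then, for every $\lambda>0$, the basins of finitely many ergodic acips cover almost all of*
$$\Big\{(\omega,x):\ \limsup_n\tfrac1n\log|(f^n_\omega)'(x)|>\lambda\Big\}.$$

In dimension two, one cannot replace $\chi$ by the pointwise Lyapunov exponent, and finiteness cannot be made uniform in $q$.

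**Proposition 4.** *There are systems satisfying $(S_\infty)$ on a two-dimensional disc with either of the following properties.*

*(a) On a set of positive $\mathbf m$-measure, $\lim\frac1n\log|Df^n_\omega(x)v|=\frac12\log2$ for all $v\ne0$, but almost no point of this set lies in the basin of an acip.*

*(b) There are infinitely many ergodic acips with $\lambda_{\min}\ge\frac14\log2$.*

### 1.3. Previous results and what is new

**Random interval maps.** Keller [Ke] proved that a positive upper exponent on a set of positive measure gives an acip for multimodal maps with nonpositive Schwarzian derivative. Buzzi [Bz] treated random Lasota–Yorke maps that expand on average.

Araújo and Solano [AS, Theorem A] proved a version of Corollary 3 under the following additional hypotheses:

- a positive $\liminf$ in place of the $\limsup$;
- uniform bounds on $\#S_\omega$ and on the derivatives;
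- a Polish base, with $\theta$ and $\omega\mapsto f_\omega$ continuous almost everywhere;
- either smooth maps with equicontinuous derivatives, or strong non-recurrence of the discontinuities.

Corollary 3 removes all of these. Theorem 1 also removes the Schwarzian condition.

**One smooth map in dimension one.** Delplanque [D] proved existence, finiteness and covering by basins for a single $C^r$ map of the interval or circle, with threshold $R/r$. Theorem 1(a) extends this to random maps and to every dimension, with the same constant $1/r$.

That constant cannot be lowered. For integer $r\ge2$, Burguet [B1, Appendix A] constructed a $C^r$ interval map with $\chi=R/r>0$ on a set of positive measure whose empirical measures converge to a Dirac mass.

**Higher dimension.** The theorems of Alves–Bonatti–Viana [ABV] and Pinheiro [P], and the random versions in [AA] and [AS], assume a non-degenerate critical set and slow recurrence to it. Theorem 1(a) needs neither assumption. To my knowledge, this is new even for a single $C^\infty$ map in general dimension. We do not treat the higher-dimensional maps with discontinuities or unbounded derivative that some of those papers allow.

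For diffeomorphisms, Burguet [B2] and Ben Ovadia–Burguet [BB] construct SRB and generalized $u$-Gibbs measures from positive exponents. The threshold in [BB] for $k$ expanding directions is $3k^2/(r-1)$ times the growth rate of the derivatives. Those results do not involve critical points. A work of Delplanque entitled *SRB measures for $C^r$ surface endomorphisms* is cited in [DL]. I have not seen it, and I make no priority claim for a single surface map.

**Method.** We use Yomdin's idea [Y] of approximating a high iterate, at small scales, by a polynomial of fixed degree. A loss with exponent $1/(r-1)$ also appears in the reparametrization lemmas of [B2] and [D]. We replace reparametrizations by the Remez inequality and an exact decomposition into uniform measures on dyadic cells, in the spirit of standard pairs [CD]. A martingale argument then shows that the cell is large with positive upper frequency. As in [ABV] and [AS], finiteness follows from a lower bound on the measure of invariant sets.

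## 2. Preliminaries

### 2.1. Invariant sets

Call a measurable set $E\subset X$ *invariant* if $E=X\cap F^{-1}E$. These sets form a $\sigma$-algebra on $X$.

The map $F:X\to X$ is nonsingular: preimages of $\mathbf m$-null sets are null. Indeed, $\theta$ preserves $\mathbb P$, and $f_\omega$ is a local diffeomorphism at regular points. Consequently:

$$\text{an invariant set of full $\mu$-measure contains $\mathbf m$-almost all of }\mathcal B(\mu).\tag{1}$$

This applies to the set where the Birkhoff averages of a function converge to its integral, which proves the assertion about basins in §1.1.

Write $\Sigma_n\varphi=\sum_{k<n}\varphi\circ F^k$. If $\varphi:X\to\mathbb R$ is bounded above by an integrable function of $\omega$, then for each fixed $j\ge0$, almost everywhere,
$$\Sigma_{n+j}\varphi\le\Sigma_n\varphi+o(n).\tag{2}$$

We use the following case of the Neveu decomposition [Kr, §3.4, Theorem 4.6], applied to the transfer operator.

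> Let $T$ be a nonsingular map of a finite measure space with no absolutely continuous invariant probability. Then there are a bounded function $h>0$ and integers $0\le k_1<k_2<\cdots$ such that $\sum_i h\circ T^{k_i}\in L^\infty$.

For such an $h$ and every $J\ge1$,
$$\Big\|\frac1N\sum_{j<N}h\circ T^j\Big\|_\infty\le\frac1J\Big\|\sum_i h\circ T^{k_i}\Big\|_\infty+\frac{2k_J}N\|h\|_\infty .$$
The left side therefore tends to $0$. Taking $D=\{h\ge t\}$ with $t>0$ small gives sets $D$ with complement of arbitrarily small measure such that, for every $p\ge1$,
$$\Big\|\frac1N\sum_{j<N}1_D\circ T^{jp}\Big\|_\infty\longrightarrow0 .\tag{3}$$

### 2.2. Cells

Regard $M$ as a domain in a closed Riemannian $d$-manifold $\widehat M$. Balls and distances are taken in $\widehat M$. Fix $r_0\in(0,1]$ such that balls of radius at most $r_0$ are geodesically convex normal balls.

Triangulate $M$ smoothly and cut each $d$-simplex barycentrically into $d+1$ cubes. This writes $M$ as a finite union of bi-Lipschitz images of $[0,1]^d$ with disjoint interiors. For $M=[0,1]$, use only the identity map.

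A *cell of generation $j\ge0$* is the image $Q$ of an open dyadic cube of side $2^{-j}$. Put $\ell(Q)=2^{-j}$, and let $u_Q$ be normalized volume on $Q$. Cells are open and connected, and any two are nested or disjoint. The finitely many cells of each generation cover almost all of $M$. There is $K\ge1$ such that, for every cell and every $t>0$,
$$\operatorname{diam}Q\le K\ell(Q),\qquad u_Q\{x:\operatorname{dist}(x,\partial Q)\le t\ell(Q)\}\le Kt.\tag{4}$$

### 2.3. Tameness

Through §5, $r$ is finite, $s=r-1$, and $\eta>1/s$ is fixed. For $\delta\in(0,1]$ and $t>0$, put
$$\kappa(t)=\min(1,t/\delta)^\eta,\qquad \psi(t)=\log(t\kappa(t))=\log t-\eta\log^+(\delta/t).$$
The function $\psi$ is increasing and satisfies $\psi(t)\le\log t$. Also, $\psi(Ct)\le\psi(t)+(1+\eta)\log C$ for $C\ge1$.

Let $U\subset\operatorname{int}M$ be open, and let $g:U\to M$ be a $C^1$ local diffeomorphism. Write $a=\operatorname{co}(Dg)$ and $J=|\det Dg|$. The next definition involves constants $C_0\ge1/r_0$ and $\beta\in(0,1]$, which will be fixed in Lemma 5.

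**Definition.** Let $Q$ be a cell, $b\ge1$ and $\tau\in(0,1)$. A point $x\in Q\cap U$ is *$\tau$-good* if the ball
$$B\big(x,\ \tau\,\ell(Q)\,\kappa(a(x))/b\big)$$
lies in $Q\cap U$ and every $y$ in this ball satisfies
$$C_0^{-1}\le \frac{a(y)}{a(x)}\le C_0,\qquad\Big|\log\frac{J(y)}{J(x)}\Big|\le C_0\tau^\beta .$$
The map $g$ is *$b$-tame on $Q$* if $\ell(Q)\sup_U a\le b$ and, for every $\tau\in(0,1)$,
$$u_Q\{x\in Q\cap U: x\text{ is not $\tau$-good}\}\le C_0\tau^\beta .$$

Tameness persists when $b$ or $C_0$ is increased.

## 3. All iterates are tame with the same constants

**Lemma 5.** *There are $C_0$ and $\beta$, depending only on $M,r,\eta$, with the following property. For every $p\ge1$ and $\delta\in(0,1]$, there are measurable functions $\rho:\Omega\to(0,1]$ and $\Lambda:\Omega\to[1,\infty)$, with $\log\Lambda\in L^1$, such that $g=f^p_\omega|_{U^p_\omega}$ is*

- *$\Lambda(\omega)$-tame on every cell;*
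- *$1$-tame on every cell with $\ell(Q)\le\rho(\omega)$.*

The essential point is that $C_0$ and $\beta$ do not depend on $p$ or $\delta$.

*Proof.* The letter $C$, and the constants implicit in $\asymp$, depend only on $M,r,\eta$. By enlarging $C_0$, it suffices to treat $\tau$ below a small constant with the same dependence.

Write $U=U^p_\omega$, $\ell=\ell(Q)$ and $\gamma=\eta-1/s>0$. Partition $Q\cap U$ into the sets
$$G_k=\{x\in Q\cap U:\ 2^{-k-1}<\min(1,a(x)/\delta)\le2^{-k}\},\qquad k\ge0 .$$
On $G_k$,
$$a(x)>\delta2^{-k-1},\qquad\kappa(a(x))\le2^{-k\eta}.\tag{5}$$

**Case $(S_r)$.** Fix a finite atlas of $\widehat M$ whose charts are bi-Lipschitz and extend smoothly to their closures. By the chain rule, there is $A_p(\omega)\ge1$ with $\log A_p\in L^1$ that bounds both the Lipschitz constant of $f_\omega^p$ and the $C^r$ norms of its local representatives.

Let $\rho$ be the largest number $2^{-j}$, $j\ge0$, such that
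$$A_p\rho\le c,\qquad A_p\rho^s\le\delta .$$
Here $c=c(M)\in(0,1]$ is small enough that, whenever $\ell\le\rho$, each of $\overline Q$ and $f^p_\omega(\overline Q)$ lies in a chart. Put $\Lambda=1/\rho$. Then $\log\Lambda\in L^1$.

It suffices to prove $1$-tameness when $\ell\le\rho$. Indeed, subdividing a larger cell into cells of size $\rho$ then shows that $g$ is $(\ell/\rho)$-tame on it, hence $\Lambda$-tame.

Assume $\ell\le\rho$, so that $\ell\sup a\le1$. We work in coordinates, where the conorm of the matrix $Dg$ is comparable to $a$.

*Step 1: polynomial approximation.* Remove the points within $C\tau^{1/2}\ell$ of $\partial Q$, and call the remainder $Q^*$. By (4), the removed set has $u_Q$-measure at most $C\tau^{1/2}$.

Fix $k$ and set
$$\sigma=\sigma_k=(\tau2^{-k\gamma})^{1/4},\qquad t=\sigma^2\ell\,2^{-k/s}\le\tau^{1/2}\ell .$$
By (5), the ball in the definition of a good point $x\in G_k$ has radius at most $\sigma^2t$.

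Take a grid of cubes of side $t$, and consider a grid cube $T$ meeting $G_k\cap Q^*$. If the constant defining $Q^*$ is large enough, the concentric triple $3T$ lies in $Q$. Let $P$ be the matrix-valued Taylor polynomial of $Df^p_\omega$ of degree $\lceil s\rceil-1$ at the centre of $T$. For every $x\in G_k\cap T$,
$$\sup_{3T}\|Df^p_\omega-P\|\le CA_pt^s\le C\delta2^{-k}\sigma^{2s}\le C\sigma^{2s}a(x).\tag{6}$$
Since $\sigma\le\tau^{1/4}$ is small, $P(x)$ is invertible and $\operatorname{co}(P(x))\asymp a(x)$.

*Step 2: removing small values of two polynomials.* Let
$$\phi_1=\det P,\qquad\phi_2=\|\operatorname{adj}P\|_{\mathrm{HS}}^2,$$
where $\operatorname{adj}$ is the adjugate matrix, equal to $1$ if $d=1$. These are nonzero polynomials of degree at most $N=2d\lceil s\rceil$. Wherever $P$ is invertible,
$$\operatorname{co}(P)\asymp|\phi_1|/\sqrt{\phi_2}.\tag{7}$$

Every nonzero real polynomial $\phi$ of degree at most $N$ satisfies
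$$\operatorname{Leb}\{x\in T:|\phi(x)|\le\sigma\max_T|\phi|\}\le4d\,\sigma^{1/N}\operatorname{Leb}(T),
\qquad \sup_{3T}|\nabla\phi|\le \frac Ct\max_T|\phi| .$$
The first inequality is the Remez inequality of Brudnyi and Ganzburg [BG]. The second follows from scaling and the equivalence of norms on polynomials of degree at most $N$.

Remove from $G_k\cap T$ the points where $|\phi_i|\le\sigma\max_T|\phi_i|$ for $i=1$ or $i=2$. For fixed $k$, the cubes have disjoint interiors and lie in $Q$. The total $u_Q$-measure removed, over all cubes and all $k$, is therefore at most
$$C\sum_{k\ge0}\sigma_k^{1/N}\le C\tau^{1/(4N)} .$$

*Step 3: the remaining points are good.* Let $x\in G_k\cap Q^*\cap T$ remain, and let $\operatorname{dist}(x,y)<\sigma^2t$. Then $y\in3T$, and
$$|\phi_i(y)-\phi_i(x)|\le C\sigma^2\max_T|\phi_i|\le C\sigma|\phi_i(x)|\qquad(i=1,2).$$
Thus $P(y)$ is invertible, and (7) gives $\operatorname{co}(P(y))\asymp a(x)$. By (6),
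$$\|P(y)^{-1}Df^p_\omega(y)-I\|\le C\sigma^{2s}.$$
Hence $y\in U$ and $a(y)\asymp a(x)$. Using this estimate at both $x$ and $y$, together with the estimate for $\phi_1$, gives
$$\Big|\log\frac{|\det Dg(y)|}{|\det Dg(x)|}\Big|\le C(\sigma+\sigma^{2s})$$
in coordinates. The smooth volume densities of the two charts contribute at most $CA_p\operatorname{dist}(x,y)\le C\tau$ to $|\log (J(y)/J(x))|$. This proves tameness with $\beta=\min(1/(4N),s/2)$.

**Case $(I_r)$.** Put $S^*=[0,1]\setminus U$ and $\Pi=\prod_{j<p}A(\theta^j\omega)$. Each $f^j_\omega$ is continuous and strictly monotone on each component of $U^j_\omega$. By induction, $S^*$ is finite and $U$ has at most $\Pi$ components. Also, $a=J=|g'|\le\Pi$.

Let $v=a^{1/s}$. By the chain rule and the product inequality for variation, $v$ has variation at most $p\Pi^{1+1/s}$ on each component of $U$. Let $\nu$ be its total variation measure on $U$. This measure is nonatomic because $v$ is continuous on $U$, and its mass is at most $p\Pi^{2+1/s}$. Define
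$$\Theta(Q)=\#(S^*\cap Q)+\delta^{-1/s}\nu(Q).$$

We claim that $g$ is $b$-tame on $Q$, with $\beta=1/2$, whenever
$$b\ge\max\{1,\ \Theta(Q)/2,\ \ell\sup a\}.$$
First remove the points within $\tau\ell/b$ of $(S^*\cap Q)\cup\partial Q$. Their $u_Q$-measure is at most $6\tau$.

Put $t_k=\tau\ell2^{-k\eta}/b$. By Fubini's theorem,
$$\int\nu(B(x,t_k)\cap Q)\,du_Q(x)\le\frac{2t_k\nu(Q)}\ell\le4\tau2^{-k\eta}\delta^{1/s}.$$
Remove from $G_k$ the points where the integrand exceeds $\tau^{1/2}(\delta2^{-k-1})^{1/s}$. By Markov's inequality, they have measure at most $C\tau^{1/2}2^{-k\gamma}$. The sum over $k$ is at most $C\tau^{1/2}$.

If $x\in G_k$ remains, then $B(x,t_k)\subset Q\cap U$. By (5), every $y$ in this ball satisfies $|v(y)-v(x)|\le\tau^{1/2}v(x)$. Hence $|\log(a(y)/a(x))|\le2s\tau^{1/2}$ for small $\tau$. This proves the claim.

Take $\Lambda=1+\Theta((0,1))+\Pi$. The bounds above give $\log\Lambda\in L^1$. Let $\rho$ be the largest $2^{-j}\le1/\Pi$ such that $\Theta(Q)\le2$ for all cells with $\ell(Q)\le2^{-j}$. Such a number exists because $S^*$ is finite and $\nu$ is finite and nonatomic.

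It remains to check measurability in $\omega$. The set $\{(\omega,x):x\notin U^p_\omega\}$ is measurable. Since $\mathbb P$ is complete, the measurable projection theorem shows that $\{\omega:S^*\cap I\ne\emptyset\}$ is measurable for each interval $I$. Both $\#(S^*\cap Q)$ and $\nu(Q)$ are suprema over finite families of disjoint rational intervals in $Q$. For the former, count the intervals meeting $S^*$. For the latter, add the absolute increments of $v$ over closed intervals missing $S^*$. Thus $\Theta(Q)$, $\Lambda$ and $\rho$ are measurable. ∎

## 4. An exact splitting of uniform measures

The next lemma writes the image of a uniform measure exactly as a mixture of uniform measures. Because the identity is exact, distortion does not accumulate under iteration.

**Lemma 6.** *There is $C_1\ge1$, depending only on $M,r,\eta$, with the following property. Suppose $g$ is $b$-tame on $Q$. Then there are countably many weights $w_i>0$, cells $Q'_i$ and continuous maps $h_i:Q_i'\to Q\cap U$ with $g\circ h_i=\mathrm{id}$ such that, writing $\alpha_i=\sup_{h_i(Q_i')}a$:*

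1. $\sum_iw_i\,(h_i)_*u_{Q_i'}=u_Q|_U$;
2. $\operatorname{Lip}(h_i)\le C_1/\alpha_i$;
3. *for each $\tau\in(0,1)$, the indices with $\ell(Q_i')<\tau\,\ell(Q)e^{\psi(\alpha_i)}/b$ have total weight at most $C_1\tau^\beta$.*

*Proof.* A *branch* is a pair $(Q',h)$, where $Q'$ is a cell and $h:Q'\to Q\cap U$ is continuous, such that
$$g\circ h=\mathrm{id},\qquad \operatorname{Lip}(h)\cdot\sup_{h(Q')}a\le C_0^2 .$$
It passes *through $x$* if $x\in h(Q')$.

The restriction of a branch to a subcell is a branch. Since $g$ is a local diffeomorphism and cells are connected, two branches over the same cell either coincide or have disjoint open images. There are therefore countably many branches, and at most one of each generation passes through a given point.

We ignore the null set of $x\in Q\cap U$ for which $g(x)$ fails to lie in a cell of every generation.

*Branches through good points.* Let $x$ be $\tau$-good. Put
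$$t=\frac{\tau\ell(Q)\kappa(a(x))}b,\qquad t'=\frac{t\,a(x)}{C_0}=\frac{\tau\ell(Q)e^{\psi(a(x))}}{C_0b}\le\frac1{C_0}\le r_0 .$$
Lift the radial geodesics of $B(g(x),t')$ through $g$, starting at $x$. On $B(x,t)$ we have $a\ge a(x)/C_0$. The lift of a geodesic of length less than $t'$ thus stays in a compact subset of $B(x,t)$, and exists to its end.

Lifts through a local homeomorphism depend continuously on the path. Their endpoints therefore define a continuous inverse branch
$$H:B(g(x),t')\to B(x,t),\qquad H(g(x))=x .$$
By convexity of the ball, $\operatorname{Lip}(H)\le C_0/a(x)$. Moreover, $a\le C_0a(x)$ on the image of $H$.

Let $j(x,\tau)$ be the least $j$ with $K2^{-j}<t'$. Restricting $H$ to the cell of this generation containing $g(x)$ gives a branch through $x$, and
$$2^{-j(x,\tau)}\ge t'/(2K).\tag{8}$$
Almost every point of $Q\cap U$ is good for some $\tau$. For almost every $x$, the generations of the branches through $x$ therefore form a half-line of integers.

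*Weights.* For a branch $(Q',h)$, let $c=\inf_{h(Q')}1/J$. If $h$ extends to a branch over the parent cell of $Q'$, let $c^-$ be the corresponding infimum for that extension. Otherwise let $c^-=0$. Give the branch the weight
$$w=(c-c^-)\,\frac{\operatorname{vol}Q'}{\operatorname{vol}Q}\ge0 .$$
The density of $w\,h_*u_{Q'}$ with respect to $u_Q$ is $(c-c^-)J\,1_{h(Q')}$.

At $x$, the densities of the branches of generation at most $j$ telescope to $c_j(x)J(x)$, where $c_j(x)$ is the value of $c$ for the generation-$j$ branch through $x$. By continuity, $c_j(x)J(x)\to1$. Keeping the branches with positive weight proves assertions 1 and 2.

*The tail estimate.* If $x$ is $\tau$-good, then
$$c_{j(x,\tau)}(x)J(x)\ge e^{-C_0\tau^\beta}\ge1-C_0\tau^\beta .\tag{9}$$
Any branch $i$ through $x$ has $\operatorname{Lip}(h_i)\ge\|Dh_i(g(x))\|=1/a(x)$, so $\alpha_i\le C_0^2a(x)$. By (8), those of generation at most $j(x,\tau)$ satisfy
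$$\ell(Q_i')\ge\frac{\tau\,\ell(Q)e^{\psi(\alpha_i)}}{C'b},\qquad C'=2KC_0^{3+2\eta}.$$
By (9), the branches violating this inequality have total density at most $C_0\tau^\beta$ at good points. At other points their total density is at most $1$. By tameness, their total weight is at most $2C_0\tau^\beta$.

Replacing $\tau$ by $C'\tau$ proves assertion 3. When $C'\tau\ge1$, use $\sum_i w_i\le1$ instead. ∎

## 5. Invariant sets are large and carry acips

Set
$$C_*=2+C_1/\beta .$$
This constant depends only on $M,r,\eta$, and $C_*>\log C_1$. For $p\ge1$ and $\delta\in(0,1]$, define the invariant set
$$W_{p,\delta}=\Big\{z\in X:\ \limsup_n\frac1n\sum_{k<n}\psi(a_p(F^kz))>C_*\Big\}.$$

**Proposition 7.** *For each $p$ and $\delta$ there is $c_*>0$ such that every invariant set $E\subset W_{p,\delta}$ with $\mathbf m(E)>0$ satisfies $\mathbf m(E)\ge c_*$ and carries an acip.*

*Proof.* Write $\omega_k=\theta^{kp}\omega$. For every integrable $\varphi\ge0$ on $\Omega$, Birkhoff's theorem for $\theta$ gives
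$$\limsup_n\frac1n\sum_{k<n}\varphi(\omega_k)\le p\int\varphi\,d\mathbb P\quad\text{almost surely}.\tag{10}$$
This does not require $\theta^p$ to be ergodic.

Take $\rho$ and $\Lambda$ from Lemma 5. By dominated convergence, choose $L\ge1$ such that
$$e(\omega)=\log\Lambda(\omega)\cdot1_{\{\log\Lambda>L\ \text{or}\ \rho<1/L\}}(\omega)$$
satisfies $p\int e\,d\mathbb P\le1$. Let $\mathcal K$ be the finite family of cells with $\ell(Q)\ge1/L$, and let $v_0=\min_{Q\in\mathcal K}\operatorname{vol}Q$. We will prove the proposition with
$$c_*=\frac{v_0}{pL}.$$

**Step 1: disjoint blocks of time.** Let
$$E'=\Big\{z\in E:\ \limsup_n\frac1n\sum_{k<n}\psi(a_p(F^{kp}z))>C_*\Big\}.$$
By (2), the upper limit defining $W_{p,\delta}$ can almost everywhere be computed along multiples of $p$. Splitting the sum into residue classes modulo $p$ shows that, for almost every $z\in E$, some $F^jz$ with $0\le j<p$ lies in $E'$. Nonsingularity gives $\mathbf m(E')>0$.

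**Step 2: a random sequence of cells.** Fix $\omega$, and put $g_k=f^p_{\omega_k}$ and $U_k=U^p_{\omega_k}$. For each cell $Q$, let $b_k(Q)=1$ if $\ell(Q)\le\rho(\omega_k)$, and $b_k(Q)=\Lambda(\omega_k)$ otherwise. Then
$$\log b_k(Q)\le L\,1_{\{Q\in\mathcal K\}}+e(\omega_k).\tag{11}$$
For each $k$ and $Q$, fix the splitting given by Lemma 6 for $g_k|_{U_k}$ and $b_k(Q)$. We will not need these splittings to depend measurably on $\omega$.

Choose $x_0$ with law $\mathrm{vol}$. Put $x_{k+1}=g_k(x_k)$ and $z_k=(\omega_k,x_k)$. Let $Q_0$ be the generation-zero cell containing $x_0$.

Suppose $Q_k$ has been defined. If $x_k\notin U_k$, the sequence of cells stops. Otherwise, use fresh independent randomness to choose an index $i=i_k$ in the splitting of $Q_k$, with probability
$$\frac{d\big(w_i(h_i)_*u_{Q_i'}\big)}{du_{Q_k}}(x_k).$$
These probabilities sum to one almost everywhere on $Q_k\cap U_k$, by Lemma 6(1). Set $Q_{k+1}=Q_i'$, and denote the chosen inverse branch by $h^{(k)}$.

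Let $\mathcal F_k$ be generated by $Q_0$ and the outcomes of the first $k$ steps, each outcome being an index or a stop. We claim that

$$\text{given }\mathcal F_k,\text{ the law of }x_k\text{ is }u_{Q_k},\text{ whenever }Q_k\text{ is defined}.\tag{12}$$

This holds for $k=0$. If it holds for $k$, the conditional joint law of $(i_k,x_k)$ is $w_i(h_i)_*u_{Q'_i}$. So index $i$ has conditional probability $w_i$, and given this index, $x_{k+1}$ has law $u_{Q_i'}$. This proves (12), and also shows that $x_k=h^{(k)}(x_{k+1})$ almost surely.

Write $\operatorname{Prob}$ and $\mathbb E$ for probability and expectation in this process. Let $\mathcal G$ be the event $\{z_0\in E'\}$. On $\mathcal G$, the process almost surely never stops. By Step 1, $\operatorname{Prob}(\mathcal G)>0$ for a set of $\omega$ of positive measure. Below we take $\omega$ in this set, outside the null sets where the almost-everywhere statements being used fail.

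**Step 3: large cells have positive upper frequency.** Put
$$\xi_k=\log^+\frac{\ell(Q_k)\,e^{\psi(\alpha_{i_k})}}{b_k(Q_k)\,\ell(Q_{k+1})},$$
with $\xi_k=0$ if $Q_{k+1}$ is undefined. This variable is $\mathcal F_{k+1}$-measurable. By Lemma 6(3),
$$\operatorname{Prob}(\xi_k>t\mid\mathcal F_k)\le C_1e^{-\beta t}\qquad(t>0).$$
Its conditional mean is thus at most $C_1/\beta$, and its second moment is bounded uniformly in $k$. The strong law for martingale differences gives, almost surely,
$$\limsup_n\frac1n\sum_{k<n}\xi_k\le C_1/\beta .$$

On $\mathcal G$,
$$\psi(a_p(z_k))\le\psi(\alpha_{i_k})\le\xi_k+\log b_k(Q_k)+\log\ell(Q_{k+1})-\log\ell(Q_k).$$
Sum over $k<n$, and use $\ell(Q_n)\le1=\ell(Q_0)$, together with (10) and (11). We obtain
$$C_*<\frac{C_1}\beta+1+L\limsup_n\frac1n\#\{k<n:Q_k\in\mathcal K\}.$$
Hence, almost surely on $\mathcal G$,
$$\limsup_n\frac1n\#\{k<n:Q_k\in\mathcal K\}\ge\frac1L.\tag{13}$$

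**Step 4: the cells are eventually almost filled by $E$.** The sets
$$O_n=h^{(0)}\circ\dots\circ h^{(n-1)}(Q_n)$$
are determined by $\mathcal F_n$, decrease with $n$, and contain $x_0$. By Lemma 6(2),
$$\operatorname{diam}O_n\le K\prod_{k<n}\frac{C_1}{a_p(z_k)}\le K\exp\Big(n\log C_1-\sum_{k<n}\psi(a_p(z_k))\Big).$$
On $\mathcal G$, the right side tends to zero along a subsequence, since $C_*>\log C_1$. As the sets decrease, their diameters tend to zero.

Let $\mathcal H$ be the event that the process never stops and $\operatorname{diam}O_n\to0$. It belongs to $\mathcal F_\infty=\sigma(\bigcup_n\mathcal F_n)$. On $\mathcal H$, the point $x_0$ is a limit of $\mathcal F_n$-measurable points. Therefore $\mathcal H\cap\{z_0\in E\}$ belongs to $\mathcal F_\infty$, up to a null set. By Lévy's zero–one law, its conditional probability given $\mathcal F_n$ tends to $1$ almost surely on $\mathcal G$.

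Since $z_0\in E$ implies $z_n\in E$, this conditional probability is at most $u_{Q_n}(E_{\omega_n})$, by (12). Here $E_\omega$ denotes the section of $E$. Thus
$$u_{Q_n}(E_{\omega_n})\longrightarrow1\quad\text{almost surely on }\mathcal G.\tag{14}$$

Combining (10), (13) and (14) gives
$$p\,\mathbf m(E)\ge\limsup_n\frac1n\sum_{k<n}\operatorname{vol}(E_{\omega_k})\ge\frac{v_0}L .$$
So $\mathbf m(E)\ge c_*$.

**Step 5: existence of an acip.** Suppose $E$ carries no acip. Apply (3) to $F:E\to E$. We obtain $D\subset E$ with $\mathbf m(E\setminus D)<c_*/2$, and numbers $\varepsilon_N\to0$ such that
$$\frac1N\sum_{j<N}1_D(F^{(k+j)p}z)\le\varepsilon_N\tag{15}$$
for almost every $z\in E$ and all $k,N$. Nonsingularity allows us to take all $k$ at once.

Choose $\omega$ as in Step 2, so that in addition (15) holds almost everywhere on $E_\omega$, and (10) holds for $\varphi(\omega)=\operatorname{vol}((E\setminus D)_\omega)$. Let $Y_k=u_{Q_k}(D_{\omega_k})$, with $Y_k=0$ if $Q_k$ is undefined.

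If $Q_k$ is defined and $z_k\in D$, then the whole orbit of $z_0$ is regular, so $z_0\in E$ by invariance. Conversely, if $z_0\in E$, then $Q_k$ is almost surely defined. Thus (12) gives
$$Y_k=\operatorname{Prob}(z_0\in E,\ z_k\in D\mid\mathcal F_k).$$
By (15),
$$\frac1N\sum_{j<N}\mathbb E(Y_{k+j}\mid\mathcal F_k)\le\varepsilon_N.\tag{16}$$

For each fixed $j\ge1$, the averages over $k$ of $Y_{k+j}-\mathbb E(Y_{k+j}\mid\mathcal F_k)$ tend to zero almost surely. Indeed, along each residue class of $k$ modulo $j$, these are bounded martingale differences. For $j=0$ the differences vanish. Averaging (16) over $k$, and then letting $N\to\infty$, yields
$$\frac1n\sum_{k<n}Y_k\longrightarrow0\quad\text{almost surely}.$$

On the other hand, on $\mathcal G$,
$$Y_k\ge1_{\{Q_k\in\mathcal K\}}\,u_{Q_k}(E_{\omega_k})-\frac{\operatorname{vol}((E\setminus D)_{\omega_k})}{v_0}.$$
By (10), (13) and (14), almost surely on $\mathcal G$,
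$$\limsup_n\frac1n\sum_{k<n}Y_k\ge\frac1L-\frac{p\,\mathbf m(E\setminus D)}{v_0}\ge\frac1{2L}.$$
Since $\operatorname{Prob}(\mathcal G)>0$, this is a contradiction. ∎

## 6. Proofs of the main results

**Proof of Theorem 1.** If $r=\infty$, replace it by a finite $r$ for which the relevant strict inequality holds. Let $Z$ be the set in (a) or (b). It is an invariant subset of $X$. We first show that almost all of $Z$ lies in a single $W_{p,\delta}$.

Let $p$ be a multiple of $q$. The conorm is supermultiplicative, so (2) gives, almost everywhere on $X$,
$$\Sigma_n\log a_p\ge\sum_{i<p/q}\big(\Sigma_{n+iq}\log a_q-\Sigma_{iq}\log a_q\big)\ge\frac pq\,\Sigma_{n+p}\log a_q-o(n).$$
Hence $\chi_p\ge\chi_q$ almost everywhere.

In case (a), the inequality $\lambda>R/r$ lets us choose $\eta>1/(r-1)$ with
$$(1+\eta)\lambda-\eta R>0 .$$
Take $\delta=1$. Then
$$\psi(a_p)=(1+\eta)\log a_p-\eta\log^+a_p\ge(1+\eta)\log a_p-\eta R_p .$$
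Almost everywhere on $Z$, the upper Birkhoff average of $\psi(a_p)$ is therefore at least
$$p(1+\eta)\lambda-\eta\int R_p\,d\mathbb P .$$
This tends to infinity with $p$, while $C_*$ does not depend on $p$. So $Z\subset W_{p,1}$ up to a null set, for a large multiple $p$ of $q$.

In case (b), choose $\eta>1/(r-1)$ with $\eta\varepsilon<\lambda$, and take $\delta=\delta_0^p$. Then
$$\psi(a_p)\ge\log a_p-\eta\sum_{j<p}\log^+\frac{\delta_0}{a_1\circ F^j}.$$
The upper average is at least $p(\lambda-\eta\varepsilon)$ almost everywhere on $Z$. This exceeds $C_*$ for large $p$, because $C_*$ is also independent of $\delta$.

By Proposition 7, every invariant subset of $Z$ has measure zero or at least $c_*$. Up to a null set, $Z$ is therefore the union of at most $1/c_*$ atoms $Z_i$ of the invariant $\sigma$-algebra. Each $Z_i$ carries an acip $\mu_i$, which is ergodic because $Z_i$ is an atom.

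By (1), $\mathcal B(\mu_i)\subset Z_i$ up to a null set. Conversely, the set of points of $X$ that visit $\{d\mu_i/d\mathbf m>0\}$ infinitely often is invariant and has full $\mu_i$-measure. It therefore contains almost all of the atom $Z_i$. Thus $Z_i=\mathcal B(\mu_i)$ up to a null set. ∎

**Proof of Corollary 2.** Distinct ergodic acips are mutually singular, so there are at most countably many.

Let $\mu$ be one with $\mu(X)=1$. This condition is automatic if $\lambda_{\min}(\mu)>-\infty$. Birkhoff's theorem and (1) give $\chi_q=\frac1q\int\log a_q\,d\mu$ almost everywhere on $\mathcal B(\mu)$. Hence $\chi=\lambda_{\min}(\mu)$ there. Applying Theorem 1(a) to all $q$ and all rational $\lambda>R/r$ proves the first assertion.

By Kingman's theorem, $\frac1n\log a_n\to\lambda_{\min}(\mu)$ holds $\mu$-almost everywhere. The set of convergence is invariant because, on $X$,
$$a_n(Fz)\,a_1(z)\le a_{n+1}(z)\le a_n(Fz)\,\|Df_\omega(x)\| .$$
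So (1) extends this convergence to almost all of the basin.

If $\lambda_{\min}(\mu)>R/r$, then $\log a_q\in L^1(\mu)$ for some $q$. Since
$$a_q(\omega,x)\le a_1(\omega,x)\sup\|Df^{q-1}_{\theta\omega}\|,$$
it follows that $\log a_1\in L^1(\mu)$.

Under $(S_r)$, Hölder continuity of the derivative gives $a_1\le CA^C\Delta^{\min(1,r-1)}$ for some constant $C$. Thus $\log^+(1/\Delta)\in L^1(\mu)$. Birkhoff's theorem, (1) and dominated convergence now give slow recurrence. ∎

**Proof of Corollary 3.** Rescale the interval to $[0,1]$ and add its endpoints to $S_\omega$. Nonpositive Schwarzian derivative means that $|f'_\omega|^{-1/2}$ is convex on each component of the complement of $S_\omega$. So $|f'_\omega|$ has at most two intervals of monotonicity on each component. For every $s>0$,
$$\operatorname{var}\big(|f_\omega'|^{1/s}\big)\le2\,\#S_\omega\,\sup|f'_\omega|^{1/s}.$$
Hence $(I_\infty)$ holds. In each fibre, only countably many points have an orbit meeting $S$. Apply Theorem 1(a) with $q=1$. ∎

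## 7. Proof of Proposition 4

Let $\Omega$ be the $2$-adic integers with Haar measure, and let $\theta\omega=\omega+1$. Let $j(\omega)$ be the $2$-adic valuation, with $j(0)$ assigned any finite value. This function is integrable.

Let $M$ be the closed disc of radius $3$ centred at the origin of $\mathbb R^2$. Let $T(t)=2t^2-1$. On $[-1,1]$, the map $T$ preserves the arcsine law and has Lyapunov exponent $\log2$ Lebesgue almost everywhere. For $k\ge1$, put
$$\iota_k(y,t)=\big(2^{-k}(5+y)/4,\ t\big),\qquad V_k=\iota_k([-1,1]^2).$$

**(a)** We take $f_\omega=\Phi_{j(\omega)}$, where on $V_k$
$$\Phi_j(\iota_k(y,t))=\begin{cases}\iota_k(y,Tt)&\text{if }j<k,\\ \iota_k(t,y)&\text{if }k\le j<2k,\\ \iota_{k+1}(t,y)&\text{if }j\ge2k.\end{cases}\tag{17}$$

To extend these maps to $M$, fix a smooth map $G:M\to M$ equal to $(u,t)\mapsto(u,Tt)$ on $[0,1]\times[-1,1]$. Fix also a smooth function $0\le\zeta\le1$ that equals $1$ on $[-1,1]^2$ and is supported in $(-3/2,3/2)^2$. The functions $\zeta_k=\zeta\circ\iota_k^{-1}$ have disjoint supports. For $k\le j$, let $L_{j,k}$ be the affine map prescribed by (17). Set
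$$\Phi_j=G+\sum_{1\le k\le j}\zeta_k\,(L_{j,k}-G).$$
By convexity, $\Phi_j(M)\subset M$. For each integer $r$, we have $\|\Phi_j\|_{C^r}\le C_r2^{(r+1)j}$. Thus $(S_\infty)$ holds.

Consider an orbit starting in $V_1$, and let $V_{k(n)}$ be its box at time $n$. The sequence $k(n)$ depends only on $\omega$. It tends to infinity almost surely, because for each $k$ the times with $4^k\mid\omega+n$ form an arithmetic progression.

The first such time is uniformly distributed on $\{0,\dots,4^k-1\}$. By Borel–Cantelli, it is almost surely at least $3^k$ for all large $k$. The orbit cannot leave $V_k$ earlier. Hence $3^{k(n)-1}\le n$ for large $n$, and so $2^{k(n)}=o(n)$.

While the orbit is in $V_k$, its coordinates $(y,t)$ are exchanged every $2^k$ steps. At every other step, $T$ is applied to the second coordinate. Up to exchanging the two arguments, we therefore have
$$f^n_\omega(\iota_1(y,t))=\iota_{k(n)}\big(T^{n'}y,\ T^{n''}t\big),$$
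where $n'$ and $n''$ depend only on $\omega$ and $n$. The number of exchanges is $o(n)$, so $n'+n''=n-o(n)$. Moreover,
$$|n'-n''|\le3\sum_{k\le k(n)}2^k=o(n).$$
Thus $n'$ and $n''$ both equal $n/2+o(n)$.

The linear part of $\iota_{k(n)}$ and its inverse have norms at most $e^{o(n)}$. Consequently, both singular values of $Df^n_\omega$ are $2^{n/2+o(n)}$ almost everywhere on $\Omega\times V_1$.

For each $k$, these orbits eventually stay in $\Omega\times\bigcup_{l\ge k}V_l$. Suppose the basin of an acip met $\Omega\times V_1$ in positive measure. By convergence of Birkhoff averages on basins, that acip would give full mass to each of these sets. Their intersection is empty, which is impossible.

**(b)** Modify (17) by using its second line for all $j\ge k$. Each $\Omega\times V_k$ is now forward invariant. It carries the acip obtained from $\mathbb P$ and the product of two arcsine laws.

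During each period of $2^{k+1}$ steps, $T$ is applied $2^k-1$ times to each coordinate. Both fibre exponents are therefore almost everywhere equal to
$$\tfrac12(1-2^{-k})\log2\ge\tfrac14\log2 .$$
By Kingman's theorem, $\chi$ has this value almost everywhere on $\Omega\times V_k$. Corollary 2 gives an ergodic acip with this smallest exponent whose basin meets $\Omega\times V_k$ in positive measure. The exponents differ for different $k$, so these measures are distinct. ∎
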